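\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\disc}{\operatorname{disc}}

\begin{document}

\title{On entropy decompositions and the sum--product phenomenon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every finite $A\subset\CC$ satisfies
$$|A\pm A|^{13}|AA|^{18}\ge |A|^{43-o(1)}$$
for either choice of sign. In particular,
$$|A+A|+|AA|\ge |A|^{4/3+5/93-o(1)}.$$
The proof combines an entropy decomposition of $A$ with the product formula for number fields.
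\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{sumset}, \emph{difference set} and \emph{product set} of a finite $A\subset\CC$ are
$$A\pm A=\{a\pm b: a,b\in A\},\qquad AA=\{ab:a,b\in A\}.$$
Erd\H{o}s and Szemer\'edi predicted that a set of integers has almost as many sums, or almost as many products, as it possibly can.

\begin{conj}[\cite{ES}]
Let $c<2$. Every finite $A\subset\mathbb Z$ satisfies
$$|A+A|+|AA|\gg_c|A|^{c}.$$
\end{conj}

Most progress has been made over $\mathbb R$. Elekes \cite{El} obtained $c=5/4$ from the Szemer\'edi--Trotter theorem, and Solymosi \cite{So} reached every $c<4/3$ by adding points on neighbouring lines through the origin. Konyagin and Shkredov \cite{KS} were the first to pass $4/3$. After several refinements, Shakan \cite{Sh} used higher energy decompositions to reach $4/3+5/5277$. Then came $4/3+2/1167$ by Rudnev and Stevens \cite{RS}, $4/3+2/951$ by Bloom \cite{Bl}, $4/3+10/4407$ by Cushman \cite{Cu}, $135/101$ by Zhang, Wang and Zeng \cite{ZWZ}, and most recently $1.338794$ by Jia and Shen \cite{JS}. In the other direction, Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} showed that the conjecture is false over $\mathbb R$, where the true exponent is now known to be below $1.897789$ \cite{JS}.

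We raise the lower bound to $4/3+5/93=43/31=1.38709\ldots$.

\begin{theorem}\label{sumprod}
Every finite $A\subset\CC$ satisfies
$$|A+A|+|AA|\ge|A|^{4/3+5/93-o(1)}.$$
\end{theorem}

Here $o(1)$ depends only on $|A|$ and tends to $0$ as $|A|\to\infty$. We make no use of the order on $\mathbb R$, so differences can be treated along with sums. Theorem \ref{sumprod} is a consequence of the following.

\begin{theorem}\label{main}
For either choice of sign, every finite $A\subset\CC$ satisfies
$$|A\pm A|^{13}|AA|^{18}\ge|A|^{43-o(1)}.$$
\end{theorem}

Thus the exponent $43/31$ also holds for $|A-A|+|AA|$, for which \cite[Theorem 1.13]{Sh} gives $31/24$.

As in \cite{Sh}, we start by decomposing $A$. We state the decomposition in terms of Shannon entropy $H$ and mutual information $I$.

\begin{theorem}\label{decomp}
Let $0<\varepsilon<1$, let $A\subset\CC^*$ be finite and nonempty, and put $h=\log|A|$. Let $X,Z$ be independent and uniform on $A$. There are a function $F$ on $A$ and a random variable $V$, independent of $(X,Z)$ and taking at most $|A|^{O_\varepsilon(1)}$ values in $\CC^*$, such that
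$$H(F(X)\mid XZ)+I(X;XV\mid F(X))\le 3\varepsilon h+O(\log(2+h)).$$
\end{theorem}

The first term says that a typical product nearly determines the fibres of $F$ that contain its factors. The second says that multiplication by $V$ nearly hides the position of an element inside its fibre. Theorem \ref{decomp} is a much softer relative of the structure theorem of Cohen and Zakharov \cite{CZ} for sets of moderate doubling.

We now describe the rest of the argument informally. The arithmetic input is Proposition \ref{pinned}: if $U$ and $Y$ are independent and uniform on a set, and $(U,V)$ is independent of $Y$, then $Y$ and $(U-Y)V$ nearly determine $U$. Put $A_\lambda=A\cap\lambda^{-1}A$. From this input we derive entropy substitutes for
\begin{gather}
\#\{(x_i,y_i)\in A^6:x_1x_2x_3=y_1y_2y_3\}\le|A\pm A||A|^{3+o(1)},\label{model1}\\
\sum_\lambda|A_\lambda||A_\lambda\pm A_\lambda|\le|A\pm A|^{2+o(1)}.\label{model2}
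\end{gather}
We prove and use only the entropy versions. By the Katz--Koester inclusion $AA_\lambda\subset AA\cap\lambda^{-1}AA$ \cite{KK} and \eqref{model1}, if $AA$ is small then the products in $AA_\lambda$ must have many coincidences. On the other hand, \eqref{model2} strengthens Solymosi's inequality, and shows that the slices $A_\lambda$ have much smaller additive doubling than $A$. A second use of Solymosi's inequality, now inside the slices, forces the coincidences to come from a family of ratios of large energy. We then apply the Katz--Koester argument to that family.

\begin{remark}
If the term $I(x;y)$ could be removed from \eqref{mu1} below, the exponent would be $7/5$. We have not been able to remove it. Nor do we reach the bound $|A+A||AA|\ge|A|^{3-o(1)}$ discussed in \cite[Remark 1.9]{Sh}.
\end{remark}

The proof of Proposition \ref{pinned} adapts the method of the weak pinned distance theorem \cite{OAI}. The use of the product formula, of random nested grids, of complements of majority cells, and of an extremal counterexample comes from there. The positivity step is a form of Gallagher's larger sieve \cite{Ga}. Playing the additive structure of $A_\lambda$ against its product set is the idea of \cite{KS}, and the use of $AA_\lambda$ is from \cite{RS}. Lemma \ref{KK} is an entropy form of an argument of Schoen and Shkredov \cite{SS}, which Cushman, Demeter and Wu \cite{CDW} combined with a three-fold energy bound for convex sets.

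Logarithms are natural, and random variables have finite range unless stated otherwise. A \emph{copy of $x$ given $W$} has the same conditional law as $x$, and is conditionally independent of all earlier variables, given $W$. We use submodularity in the following form: if each of $Q_1,Q_2$ determines $P$, then $H(P)+H(Q_1,Q_2)\le H(Q_1)+H(Q_2)$.

\section{Main decomposition result}

We first construct a random label with the required properties. The strong functional representation lemma then turns it into a function.

\begin{lemma}[{\cite[Theorem 1]{LE}}]\label{sfrl}
Any pair $(X,L)$ can be realised with $L=F_\omega(X)$, where $\omega$ is a random variable independent of $X$, not necessarily of finite range, and
$$I(X;\omega\mid L)=O(\log(2+I(X;L))).$$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{decomp}]
Let $V_j$ be a product of $j$ independent copies of $X$, and put
$$m_j=H(V_j)-H(V_{j-1})=I(X;XV_{j-1}).$$
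These numbers lie in $[0,h]$ and, by data processing, do not increase (compare \cite{KV}). Hence some power of two $j=O_\varepsilon(1)$ satisfies $m_j-m_{2j}\le\varepsilon^2h$. Let $V,V',V^{(1)},V^{(2)},\ldots$ be independent copies of $V_{j-1}$, independent of $(X,Z)$. Then
\begin{align*}
I(X;XV\mid XZ)&\le I(X,Z;XV,ZV')-I(XZ;XV,ZV')\\
&\le2m_j-I(XZ;XZVV')\\
&=2m_j-m_{2j}-m_{2j-1}\le2\varepsilon^2h.
\end{align*}
Put $l=\lfloor1/\varepsilon\rfloor$ and $L=(XV^{(1)},\ldots,XV^{(l)})$. The coordinates of $L$ are independent given $(X,Z)$, so $I(X;L\mid XZ)\le2\varepsilon h$. The numbers
$$I(X;XV^{(i)}\mid XV^{(1)},\ldots,XV^{(i-1)})$$
do not increase with $i$ and have sum at most $h$. Therefore
$$I(X;XV\mid L)\le h/(l+1)\le\varepsilon h.$$
Now realise $L$ as in Lemma \ref{sfrl}, with $\omega$ independent of $(X,Z,V)$. We have
\begin{align*}
H(L\mid XZ,\omega)&=I(X;L,\omega\mid XZ)\le I(X;L\mid XZ)+I(X;\omega\mid L),\\
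I(X;XV\mid L,\omega)&=H(XV\mid L,\omega)-H(V)\le I(X;XV\mid L).
\end{align*}
Add these and take $F=F_\omega$ for a value of $\omega$ that does no worse than the average.
\end{proof}

\section{An expander inequality}

The next proposition takes the place of the Szemer\'edi--Trotter theorem. Its error term depends only on $N$.

\begin{prop}\label{pinned}
Let $(U,V)$ take at most $N$ values in $\CC\times\CC^*$, and let $Y\in\CC$ be independent of $(U,V)$. Suppose $U$ and $Y$ each take at most $R\le N$ values. Then
$$H(U\mid Y,(U-Y)V)\le\log R-H(Y)+o(\log N).$$
\end{prop}

All the work lies in the uniform case.

\begin{lemma}\label{uniform}
Let $B\subset\CC$ with $|B|\ge2$. Let $(U,V)$ take at most $N$ values in $B\times\CC^*$, with $U$ uniform on $B$. Given $(U,V)$, let $Y$ be uniform on $B\setminus\{U\}$. Then $H(U\mid Y,(U-Y)V)=o(\log N)$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{pinned} from Lemma \ref{uniform}]
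List the values of $U$ by decreasing probability. The law of $U$ is a mixture of uniform laws on initial segments $B_1$ of the list. If $i$ is the position of $U$, then comparison with the law proportional to $1/i$ gives
$$H(U)-\log(1+\log N)\le\E\log i\le\E\log|B_1|=H(U\mid B_1).$$
In the same way choose $B_2$ for $Y$. Next choose random subsets $B_1'\ni U$ of $B_1$ and $B_2'\ni Y$ of $B_2$, both of size $\min(|B_1|,|B_2|)$. Conditioning on these four sets lowers $H(U\mid Y,(U-Y)V)$ by at most
$$I(U;B_1)+\E\log(R/|B_2|)\le\log R-H(Y)+O(\log\log N).$$
After this conditioning, $(U,Y)$ is uniform on $B_1'\times B_2'$, which is at least a quarter of $B\times B$ for $B=B_1'\cup B_2'$. Set $V=1$ over $B\setminus B_1'$. The event $U=Y$ contributes nothing to the conditional entropy. So what remains is at most four times the entropy in Lemma \ref{uniform}, with $2N$ in place of $N$.
\end{proof}

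The plan for Lemma \ref{uniform} is as follows. Each absolute value arranges $B$ into nested clusters. In an extremal counterexample the small clusters cannot dominate, since otherwise we could pass to one of them. The product formula then forces equidistribution among the large clusters, and we contradict this at a single place.

\begin{proof}[Proof of Lemma \ref{uniform}]
Write $Z=(U-Y)V$. Suppose that for some fixed $0<\eta<1$ there are examples with $N\to\infty$ and $H(U\mid Y,Z)\ge3\eta\log N$. Implied constants in this proof may depend on $\eta$. By the Nullstellensatz, the $\mathbb Q$-algebra generated by the values of $U$ and $V$ has a homomorphism to $\overline{\mathbb Q}$ which is injective on the set consisting of $0$ and the values of $U,V,Z$. So we may assume that all values lie in a number field.

\medskip\noindent\emph{Step 1: an extremal counterexample.}
A \emph{system} consists of a subset of $B$ of size at least two and variables $(U,V,\Omega,Y)$ with the following properties. The pair $(U,V)$ lies in its original range, $U$ is uniform on the subset, $\Omega$ is arbitrary, and given $(U,V,\Omega)$ the variable $Y$ is uniform on the other points of the subset. Put $\cL=(Y,Z,\Omega)$ and
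$$\Psi=H(U\mid\cL)-\eta H(U\mid Y)-\eta H(U,V\mid\Omega).$$
For a fixed subset, $\Psi$ is an average over $\Omega$ of a continuous function of the conditional law of $(U,V)$. By Carath\'eodory's theorem and compactness, some system maximises $\Psi$. We pass to it and call its subset $B$. Then
$$\log(|B|-1)\ge H(U\mid\cL)\ge\Psi\ge\eta\log N.$$
Let $\mu$ be the uniform probability measure on $B$.

\medskip\noindent\emph{Step 2: clusters.}
Weight the places of the number field so that the product formula holds and the infinite places have total weight one. At a finite place put $d_v(u,y)=\log|u-y|_v$. At an infinite place, embed the field in $\CC$ and take a nested dyadic grid, randomly shifted, rotated and dilated so that its law is invariant under all maps $z\mapsto az+b$. Let $d_v(u,y)$ be the logarithm of the diameter of the smallest square containing $u$ and $y$.

From now on $v$ denotes a finite place, or an infinite place together with a grid, and $\int dv$ denotes the weighted sum combined with the average over grids. Each $\exp d_v$ is an ultrametric. For $u\ne y$ the error
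$$\rho_v(u,y)=d_v(u,y)-\log|u-y|_v\ge0$$
vanishes at the finite places. At an infinite place its law does not depend on $u,y$, has an exponential tail, and gives positive mass to every neighbourhood of $0$.

For $r\in\mathbb R$, call the classes of the relation $d_v\le r$ on $B$ the \emph{cells} at height $r$. If a cell $G$ has $\mu(G)>1/2$, replace it by $G^c=B\setminus G$. Any two of the resulting sets, at any heights, are nested or disjoint, and all have measure at most $1/2$. Let $\ell_v(u,y)$ be the integral over $r$ of the number of these sets at height $r$ containing both $u$ and $y$. Since
$$1_G(u)1_G(y)=1-1_{G^c}(u)-1_{G^c}(y)+1_{G^c}(u)1_{G^c}(y),$$
there is a function $g_v$ on $B$ such that
\begin{equation}\label{tree}
d_v(u,y)=g_v(u)+g_v(y)-\ell_v(u,y)\qquad(u\ne y).
\end{equation}
All terms are integrable in $v$, being $O(\max_{u\ne y}|d_v(u,y)|)$. The product formula now gives a function $\beta$ on $B$ with
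\begin{equation}\label{pf}
\int\ell_v(u,y)\,dv=\beta(u)+\beta(y)\qquad(u\ne y).
\end{equation}

For $t>0$, the relation $\ell_v\ge t$ is an equivalence relation whose classes have measure at most $1/2$. Its classes with at least two elements are the \emph{clusters of depth $t$} at $v$. We write $\iint$ for $\int dv\int_0^\infty dt$, and $\sum_C$ for the sum over these clusters. Put $\phi(p)=p\log(1/p)$ and
$$p=\PP(\ell_v(U,Y)\ge t\mid Y)\le\tfrac12,\qquad J_0=\iint\E p,\qquad J=\iint\E\phi(p).$$
Then $J_0=O(J)$, and for $0<\delta<1$,
\begin{equation}\label{mass}
\iint\sum_C\mu(C)^2\le2J_0,\qquad\iint\sum_{\mu(C)<\delta}\PP(U,Y\in C)\le\frac J{\log(1/\delta)}.
\end{equation}
By \eqref{pf}, $\E\beta(U)=J_0/2$. Averaging $\beta(u)+\beta(y)\ge0$ over $y\ne u$ gives $\beta(u)\ge-J_0$.

We also have $J_0\gg1$. Indeed, take four points of $B$ and an infinite place. With probability $\gg1$, the closest two nearly span a diagonal of a square of the grid. That square then contains exactly two of the four points, as does its complement. So one of the six pairs has $\ell_v\ge\log2$.

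\medskip\noindent\emph{Step 3: passing to a cluster.}
Define a measure on the subsets of $B$ by giving the clusters the measure $\iint\sum_C$, and giving each set $B\setminus\{u\}$ the mass $\beta(u)+J_0$. By \eqref{pf}, the sets containing two given distinct points have total mass
$$c=\sum_u(\beta(u)+J_0)>0,$$
whatever the two points are. Given $(U,Y)$, choose a set $\mathbf C$ containing both according to this measure divided by $c$.

Conditioning on $\mathbf C=C$ is the same as conditioning on $U,Y\in C$, and so gives another system. By maximality,
$$I(U;\mathbf C\mid\cL)\ge\eta I(U;\mathbf C\mid Y).$$
For $\mathcal F=Y$ or $\mathcal F=\cL$, the quantity $cI(U;\mathbf C\mid\mathcal F)$ is the integral over $C$ of $\E\phi(\PP(U,Y\in C\mid\mathcal F))$. As $\phi(1-a)\le a$, the sets $B\setminus\{u\}$ contribute at most $\E\beta(U)+J_0$. Hence
\begin{equation}\label{jump}
\eta J\le\iint\E\phi\big(\PP(\ell_v(U,Y)\ge t\mid\cL)\big)+\tfrac32J_0.
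\end{equation}

\medskip\noindent\emph{Step 4: the size of $V$.}
Put $D_v=\ell_v(U,Y)+\rho_v(U,Y)$. Let $\xi_v$ be $\log|V|_v+g_v(U)$ minus a median of this quantity given $\Omega$. Then $\xi_v$ is a function of $(U,V,\Omega)$. By \eqref{tree}, $\xi_v-D_v$ is a function of $\cL$.

Appending $\chi=1_{\xi_v\ge r}$ to $\Omega$ gives another system, so maximality implies $\eta H(\chi\mid\Omega)\le H(\chi\mid\cL)$. Integrate over $r$, and on the right shift $r$ by $\xi_v-D_v$. This gives
$$\eta\E|\xi_v|\le\int_0^\infty H(1_{D_v\ge t}\mid\cL)\,dt\le\int_0^\infty H(1_{D_v\ge t}\mid Y)\,dt.$$
An event of probability $a$ has entropy at most $a\log(e/a)$, a function which is increasing, concave and subadditive on $[0,1]$. Also $D_v\ge t$ implies $\ell_v\ge t/2$ or $\rho_v\ge t/2$. After integration over $v$, the first alternative contributes $O(J+J_0)$. The second contributes $O(1)$, by Jensen's inequality and the exponential tail. Therefore
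\begin{equation}\label{height}
\int(\E|\xi_v|+\E D_v)\,dv=O(J).
\end{equation}

\medskip\noindent\emph{Step 5: small clusters do not dominate.}
We claim that
\begin{equation}\label{JJ}
J=O(J_0).
\end{equation}
Let $\delta$ be a small constant, and fix $v$, $t$ and the value of $Y$. By concavity, the integrand in \eqref{jump} is at most $\phi(p)$. This is at most $p\log(1/\delta)$ if $p>\delta$.

Suppose instead that $p\le\delta$. Consider the events
$$E=\{\ell_v(U,Y)\ge t\},\qquad G=\{D_v-\xi_v\ge t\},$$
and let $a,a',b$ be the probabilities of $E\cap G$, $E\setminus G$ and $G$ given $Y$. Since $\cL$ determines $G$, concavity and the inequality $x\log(y/x)\le y$ bound the integrand by
$$a\log\frac ba+a'\log\frac1{a'}\le\frac\eta2\phi(p)+\delta^{\eta/2}b+a'\log\frac1p+p.$$
By \eqref{height}, $\iint\E b=O(J)$.

It remains to treat the third term. For given $(U,V,\Omega,Y)$, the set of $t$ for which $E\setminus G$ holds has length at most $|\xi_v|$. For such $t$ we have $p\ge p^*$, where $p^*$ is the proportion of $y\in B\setminus\{U\}$ with $\ell_v(U,y)\ge\ell_v(U,Y)$. Moreover $\PP(p^*\le s\mid U,V,\Omega)\le s$ for every $s$. So the third term contributes at most
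$$\int\E|\xi_v|\,dv\int_0^\delta\log(1/s)\,ds=O(\delta^{\eta/2}J).$$
Thus \eqref{jump} gives
$$\eta J\le\tfrac\eta2J+O(\delta^{\eta/2}J)+O(J_0\log(1/\delta)),$$
with constants independent of $\delta$. Taking $\delta$ small proves \eqref{JJ}.

\medskip\noindent\emph{Step 6: equidistribution.}
Let $\mathcal B$ be the event that the value taken by $U$ has probability at most $N^{-\eta/2}$ given $\cL$. Since $H(U\mid\cL)\ge\eta\log N$, we have $\PP(\mathcal B)\ge\eta/3$ for large $N$. Write $\PP'$ and $\E'$ for probability and expectation given $\mathcal B$, so that $\PP'\le3\eta^{-1}\PP$. Under $\PP'$, let $\nu_1$ be the law of $U$ given $\cL$, and $\nu_2$ the law of $Y$ given $(U,V,\Omega)$. Put
$$\disc(C)=\E'|\nu_1(C)-\mu(C)|+\E'|\nu_2(C)-\mu(C)|.$$
We claim that for every fixed $\delta>0$,
\begin{equation}\label{equi}
\iint\sum_{\mu(C)\ge\delta}\disc(C)=o(J).
\end{equation}
Let $\nu$ be $\nu_1$ or $\nu_2$, and let $\gamma=N^{-\eta/8}$. Then $\E'\nu\le3\eta^{-1}\mu$, and the largest atom of $\nu$ has expectation $O(N^{-\eta/2})$. Put $\alpha=\nu-\mu$ if all atoms of $\nu$ are at most $\gamma^2$, which has probability $1-o(1)$. Otherwise put $\alpha=0$. As $\alpha$ has total mass zero, \eqref{pf} gives
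$$\iint\sum_C\sum_{\substack{u,y\in C\\u\ne y}}\alpha(u)\alpha(y)=-2\sum_u\alpha(u)^2\beta(u)\le4\gamma^2J_0.$$
If $\mu(C)\ge\gamma$, the inner sum is at least $\alpha(C)^2-\gamma^2(\nu(C)+\mu(C))$, and the subtracted term has expectation $O(\gamma\mu(C)^2)$. If $\mu(C)<\gamma$, the inner sum is at least $-2\sum_{u\ne y}\nu(u)\mu(y)$, which has expectation $O(\PP(U,Y\in C))$. By \eqref{mass},
$$\iint\sum_{\mu(C)\ge\gamma}\E'\alpha(C)^2=o(J).$$
The clusters with $\mu(C)\ge\delta$ have total measure $O(J/\delta^2)$, so \eqref{equi} follows from Cauchy--Schwarz.

\medskip\noindent\emph{Step 7: one place.}
Suppose that along our sequence we can choose $v$, a number $t>0$ and sets $C,C'\subset B$ such that
\begin{itemize}
\item[(i)] $\mu(C),\mu(C')\gg1$ and $\disc(C),\disc(C')=o(1)$;
\item[(ii)] $\E|\xi_v|=O(t)$, and $\ell_v\ge t$ on $C\times C$;
\item[(iii)] $\E[D_v1_C(U)1_{C'}(Y)]\le(\eta/10+o(1))\,t\,\mu(C)\mu(C')$.
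\end{itemize}
We show that this is contradictory. Put $f=1_C/\mu(C)-1_{C'}/\mu(C')$. For a fixed large $T$, let $\psi(s)$ be the point of $[-Tt,Tt]$ nearest to $s$. Conditioning on $(U,V,\Omega)$ and on $\cL$ respectively, (i) gives
$$\E'[\psi(\xi_v)f(U)f(Y)]=o(t),\qquad\E'[\psi(\xi_v-D_v)f(U)f(Y)]=o(t).$$
It also gives $\PP'(U,Y\in C)=\mu(C)^2+o(1)$. The difference $\psi(\xi_v)-\psi(\xi_v-D_v)$ lies in $[0,D_v]$. It is at least $t$ when $U,Y\in C$ and $|\xi_v|\le(T-1)t$. Subtracting the two estimates, expanding $f(U)f(Y)$, and using the symmetry of $D_v$ in $U$ and $Y$, we find
$$t\big(1-O(1/T)-o(1)\big)\le\frac6\eta\cdot\frac{\E[D_v1_C(U)1_{C'}(Y)]}{\mu(C)\mu(C')}\le\Big(\frac35+o(1)\Big)t.$$
This is false for large $T$. It remains to make the choices. After passing to a subsequence there are two cases.

First suppose $J\to\infty$. By \eqref{mass} and \eqref{JJ}, there is a fixed $\delta$ such that clusters with $\mu(C)\ge\delta$ contribute at least half of $J_0=\iint\sum_C\PP(U,Y\in C)$. Let $t_v$ be the greatest depth of such a cluster at $v$, or $0$ if there is none. Then $\int t_v\,dv\gg J$. By \eqref{height}, \eqref{equi} and Markov's inequality, some $v$ has $t_v>0$ and
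$$\E|\xi_v|=O(t_v),\quad\E\rho_v(U,Y)=o(t_v),\quad\int_0^\infty\sum_{\mu(C)\ge\delta}\disc(C)\,dt=o(t_v).$$
Put $t=t_v/2$, and consider the chain of clusters containing one of depth $t_v$ and measure at least $\delta$. It includes a cluster $C$ of depth at least $t$ and a cluster $\widehat C$ of depth at most $\eta t/10$, both with $\disc=o(1)$. Take $C'=B\setminus\widehat C$. Then $\ell_v<\eta t/10$ on $C\times C'$, and (i)--(iii) hold.

Now suppose $J=O(1)$. By \eqref{height}, there is a constant $c_1$ such that the infinite $v$ with $\E|\xi_v|+\E D_v\le c_1$ have measure at least $1/2$. At an infinite place, the relation $\ell_v\ge s$ has $O(e^{4s})$ classes. To see this, let $r$ be the least height with a cell of measure more than $1/2$. The points outside the majority square at height $r+s$ lie in a single class. That square splits into $O(e^{4s})$ squares at height $r-s$, and each of these lies in a single class.

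Put $t=20c_1/\eta$. For a small fixed $\delta$, the clusters with $\mu(C)\ge\delta$ therefore cover half of $B$ at every depth up to $2t$. By \eqref{equi}, we may choose one of the above $v$ and a depth in $[t,2t]$ at which all these clusters have $\disc=o(1)$. One of them satisfies $\E[D_v1_C(U)]\le2c_1\mu(C)$. Now (i)--(iii) hold with $C'=B$.
\end{proof}

\section{Higher energy estimates}

For the rest of the paper, fix a sign, a small $\varepsilon>0$ and a large finite $A\subset\CC^*$. Take $F$ and $V$ from Theorem \ref{decomp}, and put
$$h=\log|A|,\qquad\sigma=\log|A\pm A|,\qquad k=\sigma-h.$$
We write $a\lesssim b$ if $a\le b+O(\varepsilon h)+o(h)$, where the first error has an absolute constant and the second depends only on $\varepsilon$ and $h$. Unless stated otherwise, $V$ is independent of the other variables in sight. If $x$ is uniform on $A$ and $W$ determines $F(x)$, then
\begin{equation}\label{tame}
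I(x;xV\mid W)=H(xV\mid W)-H(V)\le I(x;xV\mid F(x))\lesssim0.
\end{equation}

Let $x$ take at most $N\le|A|^2$ values. We call $x$ \emph{flat given $W$} if the logarithm of the size of its conditional range has expectation at most $H(x\mid W)+O(\log h)$. To \emph{flatten} $x$ is to append to $W$ the integer
$$j=\min\big(\lfloor-\log\PP(x\mid W)\rfloor,\lceil\log N\rceil\big).$$
This has entropy $O(\log h)$. It does make $x$ flat, since the new conditional range has size at most $e^{j+1}$ and $\E j\le H(x\mid W)$. Any bounded number of variables may be flattened at once.

To avoid dividing by zero, put $x*y=x\pm y$ if this is nonzero, and $x*y=x$ otherwise. Then $(ax)*(ay)=a(x*y)$, and the pair $(x*y,y/x)$ determines $(x,y)$. Also $H(x*y)\le\sigma+\log2$ for $x,y\in A$.

Suppose that $x\in A$ is flat given $W$, and that $\tilde x$ is a copy of it given $W$. Let $V'$ take at most $|A|^{O_\varepsilon(1)}$ values in $\CC^*$ and be independent of $(x,\tilde x)$ given $W$. Proposition \ref{pinned}, applied for each value of $W$ with $Y=\mp\tilde x$, shows that $H(x\mid W,\tilde x,(x*\tilde x)V')=o(h)$. Consequently
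\begin{equation}\label{expand}
H((x*\tilde x)V')\gtrsim H(x\mid W)+H(V'\mid W).
\end{equation}

We begin with the version of \eqref{model1}. The submodularity step in the next lemma is that of M\'ath\'e and O'Regan \cite{MO}.

\begin{lemma}\label{ratio}
Let $x\in A$ be flat given $W$, and let $\tilde x$ be a copy of $x$ given $W$. Then
$$H(x\mid W)+H(x\mid x/\tilde x)\lesssim\sigma+I(x;xV).$$
\end{lemma}

\begin{proof}
Put $s=x*\tilde x$. Each of $(s,V)$ and $(xV,\tilde xV)$ determines $sV$, and together they determine $(x,\tilde x,V)$. Hence
$$H(sV)+H(x\mid xV,\tilde xV)\le H(s)+H(V).$$
Now apply \eqref{expand} and $H(x\mid xV,\tilde xV)\ge H(x\mid x/\tilde x)-I(x;xV)$.
\end{proof}

\begin{prop}\label{T3}
Put $c(x)=H(x)+I(x;xV)$. Any random elements of $A$ with $x_1x_2x_3=y_1y_2y_3$ satisfy
$$H(x_1,x_2,x_3,y_1,y_2,y_3)\lesssim\sigma+\frac12\sum_{i=1}^3(c(x_i)+c(y_i)),$$
uniformly in their joint law.
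\end{prop}

\begin{proof}
For a random triple $T=(x,u,v)\in A^3$, define
$$\Phi(T)=2H(T)-H(xu/v)-c(x)-c(u)-c(v),\qquad r(T)=H(u\mid u/v).$$
If $T_1,T_2$ always give the same value of $xu/v$, then by submodularity
\begin{equation}\label{halves}
H(T_1,T_2)-\tfrac12\sum c\le\tfrac12(\Phi(T_1)+\Phi(T_2)),
\end{equation}
where the sum is over all six coordinates. This applies to $(x_1,x_2,y_1)$ and $(y_2,y_3,x_3)$. So it suffices to show that the maximum $\Phi^*$ of $\Phi$ satisfies $\Phi^*\lesssim\sigma$.

Given $T$, obtain $W$ from $xu/v$ by flattening $x$, and let $(\tilde x,\tilde u,\tilde v)$ be a copy of $T$ given $W$. Regroup the six variables as
$$T_1=(u,x,\tilde x),\qquad T_2=(\tilde u,v,\tilde v).$$
We have $ux/\tilde x=\tilde uv/\tilde v$ and $H(T_1,T_2)=2H(T)-H(W)$. Thus \eqref{halves} yields
\begin{equation}\label{deficit}
\Phi^*-\Phi(T_1)\le2(\Phi^*-\Phi(T))+O(\log h).
\end{equation}
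On the other hand, subadditivity and Lemma \ref{ratio} give
\begin{equation}\label{tele}
\begin{split}
\Phi(T)&\le H(T\mid xu/v)-I(x;xV)\\
&\le H(x\mid xu/v)+r(T)-I(x;xV)\lesssim\sigma+r(T)-r(T_1).
\end{split}
\end{equation}
Start from a maximiser and perform the step $T\mapsto T_1$ a total of $\lceil1/\varepsilon\rceil$ times. By \eqref{deficit}, every triple obtained has $\Phi\ge\Phi^*-o(h)$. Now average \eqref{tele} over these steps. The terms in $r$ telescope, and $0\le r\le h$.
\end{proof}

We turn to \eqref{model2}. The following notion replaces a dyadic family of popular ratios.

\begin{defn}\label{level}
A \emph{level} is a pair of random variables $(x,b)$ such that
\begin{itemize}
\item[(i)] $x$ is uniform on $A$, $(bx,1/b)$ has the same law as $(x,b)$, and $F(bx)=F(x)$;
\item[(ii)] $b$ can be coupled with a variable $V_b$ so that $V_b$ and $V_b/b$ both have the law of $V$, and $I(b;V_b)\lesssim0$.
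\end{itemize}
Its \emph{dual pair} is $(x,\tilde x)$, where $\tilde x$ is a copy of $x$ given the variable obtained from $b$ by flattening $x$. Its parameters are
$$\kappa=I(x;b),\qquad\theta=H(b)-2\kappa,\qquad\iota=I(x;\tilde x).$$
\end{defn}

One should think of $|A_b|$ as $e^{-\kappa}|A|$, and of the multiplicative energy carried by the level as $e^\theta|A|^2$.

\begin{lemma}\label{slice}
Let $(x,b)$ be a level. Suppose $W$ determines $b$, that $H(W\mid b)=O(\log h)$, and that $x$ is flat given $W$. If $\tilde x$ is a copy of $x$ given $W$, then
\begin{equation}\label{doubling}
H(x\pm\tilde x\mid W)\lesssim H(x\mid b)+2k-\theta.
\end{equation}
Moreover,
\begin{equation}\label{third}
\theta+\iota\lesssim k+\kappa.
\end{equation}
\end{lemma}

\begin{proof}
Put $s=x*\tilde x$, and take $V_b$ independent of $(W,x,\tilde x)$ given $b$. By \eqref{expand},
$$H(sV_b)\gtrsim H(x\mid b)+H(V).$$
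In the other direction,
$$H(sV_b)\le H(sV_b\mid bs)+I(s,V_b;bs)\le H(V_b/b)+I(s;bs)+I(V_b;b).$$
So $H(x\mid b)\lesssim I(s;bs)=H(bs)-H(b\mid s)$. Since $bs=(bx)*(b\tilde x)$, we conclude that
\begin{equation}\label{common}
H(x\mid b)+H(b\mid s)\lesssim\sigma.
\end{equation}
Now $H(b\mid s)=H(b)+H(s\mid b)-H(s)\gtrsim H(b)+H(x\pm\tilde x\mid W)-\sigma$. As $H(b)+2H(x\mid b)=2h+\theta$, this gives \eqref{doubling}. For the dual pair we have
\begin{equation}\label{dualmult}
H(b\mid x,\tilde x)=H(b)+H(x,\tilde x\mid b)-2h+\iota\gtrsim\theta+\iota.
\end{equation}
Since $H(b\mid s)\ge H(b\mid x,\tilde x)$, \eqref{common} also gives \eqref{third}.
\end{proof}

The small doubling in \eqref{doubling} limits the multiplicative energy of the slices. As in \cite{So}, we see this by adding points of the plane that lie on lines through the origin.

\begin{lemma}\label{solymosi}
Let $(x,b)$ be a level, and let $a$ be a random variable such that $(ax,b)$ has the same law as $(x,b)$. Then
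$$H(a\mid b)-2I(x;a\mid b)\lesssim4k-2\theta.$$
\end{lemma}

\begin{proof}
Obtain $W$ from $b$ by flattening $a$, $x$ and $ax$. Let $(\tilde x,\tilde a)$ be a copy of $(x,a)$ given $W$, and put
$$s_1=x\pm\tilde x,\qquad s_2=ax\pm\tilde a\tilde x.$$
Applying \eqref{doubling} to $(x,b)$ and to $(ax,b)$, we get
$$H(s_1\mid W)+H(s_2\mid W)\lesssim2H(x\mid b)+4k-2\theta.$$
As $H(W\mid b)=O(\log h)$, it is enough to prove
\begin{equation}\label{plane}
H(s_1\mid W)+H(s_2\mid W)\ge H(a\mid W)+2H(x\mid a,W)-o(h).
\end{equation}
Fix the value of $W$ and suppress it. Suppose $a$ takes $R$ values and has largest atom $p$. Put $\delta=\log R-H(a)$, so that $p\log R\le\delta+1$. Since $s_2-\tilde as_1=(a-\tilde a)x$, Proposition \ref{pinned} gives
\begin{align*}
H(s_1,s_2\mid\tilde a)&\ge H((a-\tilde a)x\mid\tilde a)+H(\tilde x\mid\tilde a)\\
&\ge H(a)+2H(x\mid a)-\delta-ph-o(h),
\end{align*}
where the term $ph$ accounts for the event $a=\tilde a$. We also have the trivial bound
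$$H(s_1)+H(s_2)\ge H(x)+H(ax)\ge H(a)+2H(x\mid a)-\log R.$$
Now $\min(ph,\log R)\le\sqrt{h(\delta+1)}$, and the average of $\delta$ over $W$ is $O(\log h)$. This proves \eqref{plane}.
\end{proof}

\section{Sum--product estimate}

Let $X,Z$ be independent and uniform on $A$. The product set enters only through
$$\theta_0:=H(X\mid XZ)\ge2h-\log|AA|.$$
By Theorem \ref{decomp} and symmetry,
\begin{equation}\label{fibre}
H(X\mid XZ,F(X),F(Z))\gtrsim\theta_0.
\end{equation}
All our levels come from the following construction.

\begin{lemma}\label{make}
Let $x$ be uniform on $A$, and let $W$ determine $F(x)$. There is a random variable $a$ such that $(x,a)$ is a level, $(ax,W)$ has the same law as $(x,W)$, and
$$H(a\mid x,W)\gtrsim H(x\mid W).$$
Suppose also that $y$ is uniform on $A$ and $W$ determines $F(y)$. If $W$ determines $y/x$, then $(y,a)$ is a level. If $W$ determines $xy$, then $(y,1/a)$ is a level.
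\end{lemma}

\begin{proof}
Let $(x',V')$ be a copy of $(x,V)$ given $(W,xV)$, and put $a=x'/x=V/V'$. By \eqref{tame},
$$H(a\mid x,W)\ge H(x'\mid x,W,V)=H(x\mid W,xV)\gtrsim H(x\mid W).$$
Since $V$ is independent of $(x,W)$, we also have
$$I(a;V)\le I(x';V\mid x,W)\le H(x\mid W)-H(x\mid W,xV)\lesssim0.$$
Exchanging $(x,V)$ with $(x',V')$ preserves the joint law, fixes $W$ and inverts $a$. This gives Definition \ref{level}(i) in each case. For (ii), take $V_a=V$ and $V_{1/a}=V'$.
\end{proof}

For any coupling $(x,y)$ of two uniform elements of $A$, define
$$\tau(x,y)=H(x\mid y/x,F(x),F(y))+H(x,y\mid F(x),F(y))-2h',$$
where $h'=H(X\mid F(X))=h-H(F(X))$. This measures the energy of the coupling relative to the fibres of $F$.

\begin{lemma}\label{tau}
If $(x,b)$ is a level with dual pair $(x,\tilde x)$, then $\tau(x,bx)\ge\theta$ and $\tau(x,\tilde x)\gtrsim\theta$.
\end{lemma}

\begin{proof}
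Since $F(bx)=F(x)$,
$$\tau(x,bx)\ge H(x\mid b)+H(x,b)-2H(F(x))-2h'=\theta.$$
The integer used in flattening $x$ is unchanged by $(x,b)\mapsto(bx,1/b)$. So $(bx,b\tilde x)$ has the same law as $(x,\tilde x)$. The two pairs also have the same ratio and the same values of $F$. By \eqref{dualmult},
$$H(x\mid\tilde x/x,F(x),F(\tilde x))\ge H(bx\mid x,\tilde x)\gtrsim\theta+\iota.$$
Finally, $H(x,\tilde x\mid F(x),F(\tilde x))\ge2h'-\iota$.
\end{proof}

Next comes the Katz--Koester argument.

\begin{lemma}\label{KK}
Let $x,y,z$ be uniform on $A$, with $z$ independent of $(x,y)$, and put $W=(xz,yz,F(x),F(y),F(z))$. Then
$$H(x\mid W)\gtrsim\tau(x,y)+2\theta_0-\sigma.$$
\end{lemma}

\begin{proof}
Put $\Xi=(F(x),F(y),F(z))$. Given $W$, draw three pairs independently:
\begin{itemize}
\item $(x_1,z_1)$ from the law of $(x,z)$ given $(xz,F(x),F(z))$;
\item $(y_2,z_2)$ from the law of $(y,z)$ given $(yz,F(y),F(z))$;
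\item $(x_3,y_3)$ from the law of $(x,y)$ given $(y/x,F(x),F(y))$.
\end{itemize}
Then $x_1z_1y_3=y_2z_2x_3$. Each of the six variables is uniform on $A$, and $\Xi$ determines its image under $F$. Apply Proposition \ref{T3} for each value of $\Xi$ and use \eqref{tame}. This shows that the entropy of the six variables given $\Xi$ is $\lesssim\sigma+3h'$.

On the other hand, the six variables determine $W$. So by \eqref{fibre} the same entropy is
$$\gtrsim H(W\mid\Xi)+2\theta_0+H(x\mid y/x,F(x),F(y)).$$
The lemma follows from
$$H(W\mid\Xi)=H(x,y\mid F(x),F(y))+h'-H(x\mid W).\qedhere$$
\end{proof}

We now bound $H(x\mid W)$ from above in two ways. The second is where the slices are used.

\begin{prop}\label{step}
Let $x,y$ be uniform on $A$. There is a level whose parameters $\theta_1,\iota_1$ satisfy
\begin{equation}\label{step1}
I(x;y)\gtrsim\tau(x,y)+2\theta_0-\sigma-k+\iota_1.
\end{equation}
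If $y=bx$ for a level $(x,b)$ with parameter $\theta$, then the same new level also satisfies
\begin{equation}\label{step2}
\theta_1\gtrsim4\theta+4\theta_0-2\sigma-4k.
\end{equation}
\end{prop}

\begin{proof}
Take $z$ and $W$ as in Lemma \ref{KK}, and then $a$ as in Lemma \ref{make}. Thus $(x,a)$, $(y,a)$ and $(z,1/a)$ are levels, and
\begin{equation}\label{mu0}
H(a\mid x,y,z)\gtrsim\tau(x,y)+2\theta_0-\sigma.
\end{equation}
Among these three levels choose one with the least $\kappa$, and call its parameters $\kappa_1,\theta_1,\iota_1$. Subadditivity and \eqref{third} give
\begin{equation}\label{mu1}
\begin{split}
H(a\mid x,y,z)&\le H(a)-I(x;a)-I(y;a)-I(z;a)+I(x;y)\\
&\le\theta_1-\kappa_1+I(x;y)\lesssim k-\iota_1+I(x;y).
\end{split}
\end{equation}
Together with \eqref{mu0}, this proves \eqref{step1}.

Now let $y=bx$. Since $z$ is independent of $(x,b)$,
$$H(a\mid x,y,z)\le H(a\mid b)-I(x;a\mid b)-I(z;a\mid b),$$
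and $I(z;a\mid b)\ge I(z;a)\ge\kappa_1$. As $W$ determines $b$, Lemma \ref{solymosi} applies. Hence
$$2H(a\mid x,y,z)\le\big(H(a\mid b)-2I(x;a\mid b)\big)+\theta_1\lesssim4k-2\theta+\theta_1.$$
Comparing with \eqref{mu0} and using Lemma \ref{tau}, we obtain \eqref{step2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may delete $0$ from $A$. Apply \eqref{step1} to the dual pair of a level and discard the nonnegative term $\iota_1$. By Lemma \ref{tau}, every level satisfies
\begin{equation}\label{every}
\iota\gtrsim\theta+2\theta_0-\sigma-k.
\end{equation}

Apply Lemma \ref{make} to $X$ with $W=(XZ,F(X),F(Z))$. By \eqref{fibre} and the independence of $X$ and $Z$,
$$\theta_0\lesssim H(a\mid X,Z)\le H(a)-I(X;a)-I(Z;a).$$
So one of the levels $(X,a)$ and $(Z,1/a)$ has $\theta\gtrsim\theta_0$. Call it $(x,b)$, with parameters $\kappa,\theta,\iota$. Since $I(x;bx)=h-\theta-\kappa$, \eqref{third} gives the upper bound
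\begin{equation}\label{upper}
I(x;bx)+\iota\lesssim\sigma-2\theta_0.
\end{equation}

We bound both terms on the left from below. By \eqref{every},
$$\iota\gtrsim3\theta_0-\sigma-k.$$
Proposition \ref{step}, applied to $(x,bx)$, supplies a second level with
$$\theta_1\gtrsim8\theta_0-2\sigma-4k.$$
For this level \eqref{every} gives $\iota_1\gtrsim10\theta_0-3\sigma-5k$. Then \eqref{step1} and Lemma \ref{tau} give
$$I(x;bx)\gtrsim3\theta_0-\sigma-k+\iota_1\gtrsim13\theta_0-4\sigma-6k.$$
Inserting both lower bounds into \eqref{upper}, we arrive at
$$18\theta_0\lesssim6\sigma+7k=13\sigma-7h.$$
As $\theta_0\ge2h-\log|AA|$, this says that
$$43\log|A|\lesssim13\log|A\pm A|+18\log|AA|.$$
Letting $|A|\to\infty$ and then $\varepsilon\to0$ proves Theorem \ref{main}, and hence Theorem \ref{sumprod}.
\end{proof}

\end{document}
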